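\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{MT}{Main Theorem}
\newtheorem*{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
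\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}

\title{Arithmetic surjectivity, torsors under abelian varieties\\ and the Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $B$ be a curve over a number field and let $X\to B$ be a family of torsors under abelian varieties whose closed fibres all have rational points. We prove that the class of the generic fibre is divisible in the Weil--Ch\^atelet group, and that the family has a section if $X$ satisfies the Tate conjecture for divisors. This answers a question of Graber, Harris, Mazur and Starr for all isotrivial families and for all genus one pencils whose Jacobian is a rational or a K3 surface. If Tate--Shafarevich groups over number fields are finite, then a positive answer for all families is equivalent to the Tate conjecture for their total spaces.

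\medskip
\textbf{MSC Classes:} primary 11G35, 14G12; secondary 11G10, 14C25, 14F22.
\end{abstract}

\section{Introduction}

In 2004, in the articles \cite{GHMSa} and \cite{GHMSj}, Graber, Harris, Mazur and Starr asked whether the sections of a fibration over a number field can be detected on its closed fibres. They were looking for an arithmetic counterpart of their theorem \cite{GHMS} that a proper morphism of complex varieties with a section over every curve in the base contains a dominant subfamily with rationally connected general fibre. In this analogy, the curves in the base are replaced by its points over number fields.

More precisely, let $B$ be a smooth projective geometrically connected curve over a number field $k$. A morphism $X\to B$ is called \emph{arithmetically surjective} if $X(L)\to B(L)$ is onto for every finite extension $L/k$. The article \cite{GHMSj} is devoted to the following problem.

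\begin{question}
Does an arithmetically surjective pencil of curves of genus one always have a section?
\end{question}

This is a local-global problem. Let $K=k(B)$ and let $A$ be an abelian variety over $K$. Denote by $\Sha_\omega(K,A)$ the group of classes in $H^1(K,A)$ that vanish over the completion $K_b$ for almost all closed points $b\in B$. By Hensel's lemma, its elements are the torsors whose fibre at $b$ has a $k(b)$-point for almost all $b$. One would like to know whether $\Sha_\omega(K,A)=0$. The difficulty is that all the smooth closed fibres of a nontrivial torsor may be everywhere locally soluble. One then has to find a fibre that violates the Hasse principle, with no control on the Mordell--Weil groups of the fibres.

In 2020, in \cite{ST}, Sa\"idi and Tamagawa studied the subgroup of classes that vanish over every $K_b$, and they proved that it is finite when $A$ is isotrivial. In 2022, in \cite{HS}, Harari and Szamuely proved the same finiteness for commutative algebraic groups defined over $k$. They also showed that the group can be nonzero for a torus. To our knowledge, its vanishing for abelian varieties was open even for pencils of quadratic twists of an elliptic curve.

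In the present article, we show that the answer is governed by the Tate conjecture. Given a prime $p$, we say that $A$ has \emph{property $(\mathrm T_p)$} if the cycle map
\[\Pic(X)\otimes\Q_p\longrightarrow H^2(\overline X,\Q_p(1))^{G_k}\]
is surjective for one, and hence for every, smooth projective $k$-variety $X$ with function field $K(A)$.

\begin{MT}
Let $K$ be the function field of a curve $B$ over a number field $k$, let $A$ be an abelian variety over $K$ and let $p$ be a prime number.
\begin{itemize}
\item[(i)] The group $\Sha_\omega(K,A)$ is contained in the maximal divisible subgroup of $H^1(K,A)$.
\item[(ii)] If $A$ has property $(\mathrm T_p)$, then $\Sha_\omega(K,A)$ has no $p$-torsion.
\item[(iii)] The converse of (ii) holds if the $p$-primary Tate--Shafarevich group of $A_b$ over $k(b)$ is finite for almost all closed points $b\in B$.
\end{itemize}
\end{MT}

The known cases of the Tate conjecture give the following unconditional statement.

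\begin{corollary}\label{cor}
Let $X\to B$ be a proper morphism whose generic fibre is a torsor under $A$. Assume that one of the following conditions holds:
\begin{itemize}
\item[(a)] $A$ is isotrivial, of any dimension;
\item[(b)] $K=k(t)$ and $A$ is an elliptic curve $y^2=x^3+f(t)x+g(t)$, where $f$ and $g$ are polynomials with $\deg f\le 8$ and $\deg g\le 12$.
\end{itemize}
If $X\to B$ has no section, then $X_b(k(b))=\emptyset$ for infinitely many closed points $b\in B$.
\end{corollary}

\begin{remark}
Parts (i) and (ii) do not use the finiteness of any Tate--Shafarevich group. For an arbitrary family, we only answer the Question under the Tate conjecture. By (iii), proving that $\Sha_\omega(K,A)$ always vanishes would show that the finiteness of Tate--Shafarevich groups implies the Tate conjecture for elliptic surfaces over number fields. We also obtain no bound on the degrees of the points in Corollary \ref{cor}.
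\end{remark}

Section \ref{gener} contains general lemmas on Galois cohomology and on analytic discs. In section \ref{tate}, we reformulate property $(\mathrm T_p)$ and we prove the easier part (iii). Parts (i) and (ii) occupy section \ref{main}. We start from a torsor with a rational point in each closed fibre. These points are unrelated to one another, and we assemble a $p$-adic section from them in three steps:
\begin{itemize}
\item[(1)] We first prove a reciprocity law for the reductions of these points at the places where two closed points of $B$ meet. We express it through a Brauer class on an auxiliary family, as in Manin's description of the Cassels--Tate pairing \cite{Manin}. We then move divisors on the base of that family by the method of Moret-Bailly \cite{MB}.
\item[(2)] By duality, we deduce that one can choose points in the fibres over finite fields so that, along each integral point of the base, they come from a global cohomology class.
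\item[(3)] We finally glue these classes. This step is modelled on Wiesend's construction of covers of arithmetic schemes from covers of curves (\cite{Wie}, see also \cite{KS}). Curves in positive characteristic are not available here, and we use horizontal curves with prescribed ramification instead.
\end{itemize}

\subsection*{Preliminaries on abelian schemes}

We fix a prime $p$. A \emph{character} is a continuous homomorphism to $\Q_p/\Z_p$, and $M^\vee$ is the group of characters of $M$. We write $M\{p\}$ for the $p$-primary torsion of $M$. When $M$ is finite, we also regard $M\{p\}$ as a quotient of $M$. The residue field of a finite place $v$ is denoted by $\kappa(v)$.

Let $A$ be an abelian scheme over a connected scheme $Z$ on which $p$ is invertible, and let $A^t$ be its dual. We put
\[T=T_pA,\qquad V=T\otimes\Q_p,\qquad W=A^t[p^\infty].\]
If $A(Z)$ is finitely generated, we have the Kummer sequence
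\begin{equation}\label{kummer}
0\to A(Z)\otimes\Z_p\xrightarrow{\ \delta\ } H^1(Z,T)\to T_pH^1(Z,A)\to 0,
\end{equation}
whose last term is torsion-free.

Over a non-archimedean local field $E$ of characteristic $0$, the groups $H^1(E,T)$ and $H^1(E,W)$ are dual to each other. We write $\langle q,\psi\rangle=\inv_E(\delta(q)\cup\psi)$ for $q\in A(E)$ and $\psi\in H^1(E,W)$. Assume that $A$ has good reduction and that the residue field $\kappa$ has characteristic different from $p$. Then:
\begin{itemize}
\item[$\bullet$] $H^1(E,T)=H^1(\kappa,T)=A(\kappa)\{p\}$, and hence $H^1(E,W)=A(E)^\vee=A(\kappa)^\vee$. Unramified classes vanish in $H^1(E,W)$.
\item[$\bullet$] If $E'/E$ is finite with ramification index $r$, then the reduction of $\Tr_{E'/E}(q)$ is divisible by $r$ in $A(\kappa)$ for every $q\in A(E')$.
\end{itemize}

\section{Generalities on cohomology and on discs}\label{gener}

The first lemma is well known. The argument for (i) goes back to Serre \cite{Serre}.

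\begin{lemma}\label{PT}
Let $L$ be a number field and let $S$ be a finite set of places containing those above $p$ and $\infty$. Let $A$ be an abelian scheme over $\cO_{L,S}$ and put $H=H^1(\cO_{L,S},T)=H^1(L,T)$.
\begin{itemize}
\item[(i)] If $\Lambda$ is a set of places outside $S$ of density one, then $H\to\prod_{w\in\Lambda}A(\kappa(w))\{p\}$ is injective. Equivalently, $\bigoplus_{w\in\Lambda}A(\kappa(w))^\vee\to H^\vee$ is surjective.
\item[(ii)] If $L$ is totally imaginary, then the sequence $H^1(L,W)\to\bigoplus_wH^1(L_w,W)\to H^\vee$ is exact, and $H^2(L,W)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
By Chebotarev's theorem, a class in the kernel in (i) vanishes on the kernel of $G_L\to\mathrm{GL}(T)$. It therefore comes from $H^1(\mathcal G,T)$, where $\mathcal G$ is the image of $G_L$. The group $\mathcal G$ contains a homothety $c\neq1$ by \cite{Bog}, and $c-1$ kills $H^1(\mathcal G,T)$. But the torsion subgroup of $H$ is $A(L)\{p\}$, which injects into each $A(\kappa(w))$. This proves (i). The Poitou--Tate sequence (\cite[I.4.10]{Milne}) gives, in the limit, an exact sequence
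\[H^1(L,W)\to\bigoplus_wH^1(L_w,W)\to H^\vee\to H^2(L,W)\to\bigoplus_wH^2(L_w,W).\]
For finite $w$, the group $H^2(L_w,W)$ is dual to $H^0(L_w,T)=0$. Thus (ii) follows from (i).
\end{proof}

\begin{lemma}\label{H3}
Let $Y$ be a smooth affine curve over a number field, with no point over any real completion. Then $H^3(Y,\Gm)\{p\}=0$.
\end{lemma}

\begin{proof}
It suffices to prove that $H^3(Y,\mu_{p^\infty})=0$. We may assume that $Y$ is geometrically connected over a number field $F$. Put $Y'=Y_{F(\sqrt{-1})}$, so that $\mathrm{cd}_p(Y')\le3$. No residue field of $Y$ is formally real, so $\mathrm{cd}_p(Y)$ is finite by \cite[X.6.2]{SGA4}. In degree $\mathrm{cd}_p(Y)$, cohomology is right exact, and the trace from $Y'$ to $Y$ is surjective for every $p$-primary torsion sheaf. Hence $\mathrm{cd}_p(Y)\le3$ and the trace is surjective in degree $3$. We may therefore assume that $F$ is totally imaginary.

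We then have $H^3(Y,\mu_{p^\infty})=H^2(F,H^1(\overline Y,\mu_{p^\infty}))$. The module $H^1(\overline Y,\mu_{p^\infty})$ is an extension of $M\otimes\Q_p/\Z_p$ by $J[p^\infty]$, for a Galois lattice $M$ and a Jacobian $J$. By Lemma \ref{PT}(ii), $H^2(F,J[p^\infty])=0$. Write $M$ as a quotient of a permutation lattice. Then $H^2(F,M\otimes\Q_p/\Z_p)$ is a quotient of a sum of groups $H^2(F',\Q_p/\Z_p)$ with $F'/F$ finite. These vanish by a theorem of Tate (\cite[I.4.17]{Milne}).
\end{proof}

Let $v\nmid p$ be a finite place of a number field $k$, with ring of integers $\cO_v$, and let $k_v\langle t\rangle$ be the Tate algebra. A \emph{disc} in a $k$-variety $Z$ is a point $\gamma\in Z(k_v\langle t\rangle)$. We say that it \emph{joins} the points $\gamma(0)$ and $\gamma(1)$ of $Z(k_v)$.

\begin{lemma}\label{disc}
\begin{itemize}
\item[(i)] A class in $\Br(Z)\{p\}$ takes the same value at two points joined by a disc.
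\item[(ii)] Let $J$ be a semi-abelian variety over $k_v$ and let $\gamma\in J(k_v\langle t\rangle)$. Given a neighbourhood of $0$ in $J(k_v)$, there is an integer $m$ prime to $p$ such that all the multiples of $m(\gamma(1)-\gamma(0))$ lie in it.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A class $\beta\in\Br(k_v\langle t\rangle)\{p\}$ has a residue along the special fibre of the regular scheme $\Spec\cO_v\langle t\rangle$. This residue lies in $H^1(\mathbb A^1_{\kappa(v)},\Q_p/\Z_p)=H^1(\kappa(v),\Q_p/\Z_p)$. By functoriality of residues (\cite[\S3.7]{CTS}), it is the residue of both $\beta(0)$ and $\beta(1)$.

(ii) For $E/k_v$ finite, the ring $E\langle t\rangle$ is principal and $E\langle t\rangle^\times/E^\times$ is $p$-divisible. By Kummer theory, $k_v\langle t\rangle\otimes\overline{k}_v$ has no connected abelian \'etale cover of degree a nontrivial power of $p$. So the pull-back of $p^j:J\to J$ by $\gamma-\gamma(0)$ is a torsor that comes from $k_v$. It is trivial at $0$, and hence at $1$. Thus $\gamma(1)-\gamma(0)$ is divisible by every power of $p$ in $J(k_v)$. This group is an extension of some $\Z^r$ by a profinite group. Our element therefore lies in the prime-to-$p$ part of that profinite group.
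\end{proof}

We will need curves that pass through given points and almost contain given discs. A place $w$ of a finite extension $L/k$ is said to have \emph{degree one} if $L_w=k_v$, where $v$ is the place below $w$.

\begin{lemma}\label{curve}
Let $Z$ be a smooth affine $k$-variety and let $z_i\in Z(L_i)$ be finitely many points over finite extensions $L_i/k$. Suppose given finitely many disjoint pairs $\{(i,w),(i',w')\}$, where $w$ and $w'$ are places of degree one of $L_i$ and $L_{i'}$ above a common place of $k$. For each pair, suppose given a disc $\gamma$ joining $z_{i,w}$ to $z_{i',w'}$.

Then there exist a smooth affine curve $Y$ over $k$, possibly disconnected, a morphism $Y\to Z$ and distinct closed points $y_i\in Y$ with residue fields $L_i$ that lift the $z_i$, with the following property. For each pair, $y_{i,w}$ and $y_{i',w'}$ are joined by a disc in $Y$ whose image in $Z$ is as close to $\gamma$ as we wish.
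\end{lemma}

\begin{proof}
Embed $Z$ in $\mathbb A^s$ and realize its normal bundle as a complement of the tangent bundle in $\cO_Z^s$. The addition map from the normal bundle to $\mathbb A^s$ is \'etale on an affine neighbourhood $\widetilde Z$ of the zero section. We thus have an \'etale map $\widetilde Z\to\mathbb A^s$ and a retraction $\widetilde Z\to Z$. By Newton's method, $\widetilde Z\to\mathbb A^s$ induces local homeomorphisms on points with values in $k_v$ and in $k_v\langle t\rangle$.

Index the pairs by $j$, and denote by $v_j$ and $\gamma_j$ their places and their discs. Choose $c_j\in k_{v_j}$, pairwise distinct for each place, and let $e_j$ be the Lagrange polynomials of these points for that place. Choose $r>0$ so small that $|e_j-\delta_{jj'}|<1$ on the ball of radius $r$ around $c_{j'}$ in $\overline k_{v_j}$, whenever $v_j=v_{j'}$. By weak approximation, there are generators $\tau_i$ of the extensions $L_i/k$, with distinct minimal polynomials, such that the only conjugates of the $\tau_i$ in the $j$-th ball are the two elements $\tau_{i,w}$ and $\tau_{i',w'}$ given by the $j$-th pair. Consider the maps
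\[\sigma_j:k[\tau]\to k_{v_j}\langle t\rangle,\qquad \tau\mapsto\tau_{i,w}+t(\tau_{i',w'}-\tau_{i,w}).\]
Their product has dense image. Indeed, weak approximation reduces us to $k_v[\tau]$ for a single place $v$, say of residue characteristic $l$. This ring is dense in each factor, and the powers $e_j^{l^a}$ converge to the idempotents of the product.

Let $f$ be the product of the minimal polynomials of the $\tau_i$, and choose $g_0\in k[\tau]^s$ with $g_0(\tau_i)=z_i$. Then $\sigma_j(f)$ is $t(t-1)$ times a unit, so it divides $\gamma_j-\sigma_j(g_0)$. Approximating the quotients by $g_1\in k[\tau]^s$, we obtain $g=g_0+fg_1$ such that $g(\tau_i)=z_i$ and $\sigma_j(g)$ is close to $\gamma_j$. Let $Y$ be the pull-back of $\widetilde Z$ by $g:\mathbb A^1\to\mathbb A^s$, and put $y_i=(\tau_i,z_i)$. Each $\sigma_j(g)$ lifts to a disc in $\widetilde Z$ close to $\gamma_j$. By local injectivity, this lift has the same endpoints as $\gamma_j$. Together with $\sigma_j$, it defines the required disc in $Y$.
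\end{proof}

\section{The property $(\mathrm T_p)$}\label{tate}

From now on, $U$ is an affine dense open subset of $B$ over which $A$ extends to an abelian scheme, still denoted by $A$. The group $A(U)=A(K)$ is finitely generated, and $H^1(U,A)$ injects into $H^1(K,A)$.

The Tate conjecture for divisors makes sense for every smooth $k$-variety. By Theorem 5.2 of \cite{Tate} and its proof, it holds for a variety if and only if it holds for a dense open subset, it is stable under products, and it passes to the target of a dominant rational map. It also descends along finite extensions of $k$. By Faltings, it holds for abelian varieties over finitely generated fields of characteristic $0$ (\cite{Fal}, \cite[Ch.~VI]{FW}).

\begin{proposition}\label{Tp}
The abelian variety $A$ has property $(\mathrm T_p)$ if and only if the map
\[\delta:A(U)\otimes\Q_p\to H^1(\overline U,V)^{G_k}\]
is surjective. This is the case if the Tate conjecture for divisors holds for the total space of some torsor under $A$, and also under either condition of Corollary \ref{cor}.
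\end{proposition}

\begin{proof}
The total spaces of $A$ and of $A^t$ dominate each other, so we may work with $A^t$. Since $U$ is an affine curve, the Leray spectral sequence reduces to
\[0\to H^1(\overline U,V)\to H^2(\overline{A^t},\Q_p(1))\to H^2(A^t_{\overline K},\Q_p(1))^{G_{K\overline k}}\to0.\]
The involution $[-1]^*$ acts by $-1$ on the left and by $1$ on the right, so it splits the sequence. By Faltings' theorem over $K$, the $G_k$-invariants of the right-hand term are spanned by symmetric line bundles. The anti-invariant part of $\Pic(A^t)\otimes\Q_p$ is $A(U)\otimes\Q_p$, and on it the cycle map is $\pm\delta$. This proves the equivalence.

Every torsor under $A$ dominates $A$. In case (a), after a finite extension of $k$, the total space of $A$ is dominated by the product of a curve and an abelian variety. In case (b), the minimal elliptic surface is a product, a rational surface or a K3 surface. For K3 surfaces over number fields, the Tate conjecture is a theorem of Tankeev and Andr\'e (see \cite{Andre}).
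\end{proof}

In particular, Corollary \ref{cor} follows from part (ii) of the Main Theorem.

\begin{proof}[Proof of part (iii) of the Main Theorem]
Assume that $(\mathrm T_p)$ fails. Up to isogeny, $A$ is the product of a constant abelian scheme, which has property $(\mathrm T_p)$, and of an abelian scheme $A'$ with trivial $K/k$-trace. By the Lang--N\'eron theorem, $H^0(\overline U,V_pA')=0$, and hence $H^1(U,V_pA')=H^1(\overline U,V_pA')^{G_k}$. Proposition \ref{Tp} therefore gives a class $u\in H^1(U,T)$, coming from $A'$, whose image in $T_pH^1(U,A)$ is nonzero.

Let $b\in U$ be a closed point with residue field $L$. Up to sign, the class $u(b)\in H^1(L,V_pA'_b)$ is the image of $u$ under the connecting map of the sequence of $G_L$-modules
\[0\to V_pA'_b\to H^1(\overline U,\overline b;V_pA')\to H^1(\overline U,V_pA')\to0.\]
The middle term is a direct summand of $H^2(\overline Z,\Q_p(1))$, where $Z$ is obtained by gluing two copies of $A'^t_L$ along the fibre at $b$. It is thus de Rham at the places $w\mid p$ (\cite{Bei}). By \cite[Example 3.11]{BK}, de Rham classes in $H^1(L_w,V_pA_b)$ lie in the $\Q_p$-span of $\delta(A_b(L_w))$. So $u(b)$ vanishes in $T_pH^1(L_w,A_b)$ for $w\mid p$. At the other places, this group is zero.

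The image of $u(b)$ in $T_pH^1(L,A_b)$ therefore lies in $T_p\Sha(L,A_b)$, which is zero for almost all $b$. Hence $u$ defines a nonzero element of $T_p\Sha_\omega(K,A)$.
\end{proof}

\section{Proof of the Main Theorem}\label{main}

The group $\Sha_\omega(K,A)$ is torsion, so we may treat one prime at a time. After shrinking $U$, a class in $\Sha_\omega(K,A)\{p\}$ is given by an $A$-torsor $P\to U$ such that
\begin{equation}\label{hyp}
P_b(k(b))\neq\emptyset\quad\text{for every closed point }b\in U.
\end{equation}
Let $e$ be a power of $p$ that kills $[P]$. Choose a $U$-morphism $\theta:P\to A$ with $\theta(a+q)=\theta(a)+eq$, and put $\zeta=-[\theta^{-1}(0)]\in H^1(U,A[e])$. The image of $\zeta$ in $H^1(U,A)$ is $-[P]$. For every point $a$ of $P$ above a point $b$ of $U$, we have
\begin{equation}\label{zeta}
\zeta(b)=\delta(\theta(a))\bmod e.
\end{equation}
Let $A^0$ be the $K/k$-trace of $A$. By Poincar\'e reducibility, there is a homomorphism $\pi:A\to A^0\times U$ whose restriction to $A^0\times U$ is multiplication by a nonzero integer.

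We now spread everything out. Choose a finite set $S$ of places of $k$, containing those above $2p\infty$, such that the following conditions hold with $R=\cO_{k,S}$:
\begin{itemize}
\item[$\bullet$] the curve $U$ has a model $\cU$ which is the complement of a finite \'etale divisor in a smooth projective $R$-curve, and $\cU$ has a point over a finite \'etale $R$-algebra;
\item[$\bullet$] $A^0$ extends to an abelian scheme over $R$, and $A$, $P$, $\theta$, $\zeta$ and $\pi$ extend over $\cU$.
\end{itemize}
Put $\Xi=\coprod_{v\notin S}\cU(\kappa(v))$. By an \emph{integral point} we mean a pair $(L,b)$, where $L/k$ is a totally imaginary finite extension and $b\in\cU(\cO_{L,S})$. We do not require that $L=k(b)$. We write $H_b=H^1(\cO_{L,S},b^*T)$, and we denote by $\Lambda_L$ the set of places of $L$ of degree one that do not lie above $S$. This set has density one, and each $w\in\Lambda_L$ gives a point $b(w)\in\Xi$.

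\begin{lemma}\label{points}
Let $x_1,\dots,x_r\in\Xi$ lie above distinct places. Then there is an integral point $(L,b)$ such that each $x_j$ is of the form $b(w)$ with $w\in\Lambda_L$.
\end{lemma}

\begin{proof}
This is a special case of \cite[Th\'eor\`eme 1.3]{MB}. That theorem provides an integral algebraic point whose conjugates lie in prescribed nonempty Galois-stable open sets at finitely many places, as long as one place carries no condition. At the place $v$ below $x_j$, we prescribe the set of points of $\cU(\cO_v)$ that reduce to $x_j$. At a real place, we prescribe $U(\mathbb C)\smallsetminus U(\mathbb R)$. The places above $p$ carry no condition.
\end{proof}

Fix an integral point $(L_0,b_0)$. We will prove the following more precise result.

\begin{theorem}\label{lift}
The class $\zeta$ lifts to a class $u\in H^1(\cU,T)$ such that $\cor_{L_0/k}(\pi u(b_0))$ lies in the subgroup $A^0(k)\otimes\Z_p$ of $H^1(k,T_pA^0)$.
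\end{theorem}

\begin{proof}[Proof of parts (i) and (ii) of the Main Theorem, assuming Theorem \ref{lift}]
The image of $u$ in $T_pH^1(K,A)$ is a homomorphism $\Q_p/\Z_p\to H^1(K,A)$ whose image contains $[P]$. This proves (i).

Assume $(\mathrm T_p)$. We have $H^0(\overline U,V)=V_pA^0$ by the Lang--N\'eron theorem. By Proposition \ref{Tp} and the inflation-restriction sequence, we can write $u=\delta(q)+u_0$ in $H^1(U,V)$, with $q\in A(U)\otimes\Q_p$ and $u_0\in H^1(k,V_pA^0)$. Apply $\pi$, evaluate at $b_0$ and corestrict to $k$. We find that a nonzero multiple of $u_0$ lies in $A^0(k)\otimes\Q_p$. So $u$ lies in $A(U)\otimes\Q_p$. Since the last term of \eqref{kummer} is torsion-free, $u$ lies in $A(U)\otimes\Z_p$. Hence $\zeta$ comes from $A(U)$, and $P$ is trivial.
\end{proof}

It remains to prove Theorem \ref{lift}. Consider the compact group $Q=H^1(k,T_pA^0)/(A^0(k)\otimes\Z_p)$. Until the last paragraph of the proof, we fix a character $\lambda$ of $Q$. It plays no role when $A^0=0$.

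By Lemma \ref{PT}(i), we can write $\lambda$ as a finite sum of characters $\lambda_v$ of the groups $A^0(\kappa(v))$ with $v\notin S$. We set $\lambda_v=0$ at the other finite places. For a finite extension $E/k_v$, we denote by $\lambda_E$ the character $\lambda_v\circ\Tr_{E/k_v}$ of $A^0(E)$. For an integral point $(L,b)$, we put
\[\lambda_b=\lambda\circ\cor_{L/k}\circ\, e\pi=\sum_w\lambda_{L_w}\circ e\pi\ \in H_b^\vee.\]
This character vanishes on $A_b(L)$.

\subsection{First step: a reciprocity law}

\begin{definition}
A \emph{marking} of an integral point $(L,b)$ is a family
\[\eta=(\eta_w)\in\bigoplus_{w\in\Lambda_L}A_{b(w)}(\kappa(w))^\vee\]
whose image in $H_b^\vee$ is $\lambda_b$. A family whose image in $H_b^\vee$ is zero is called \emph{null}.
\end{definition}

By Lang's theorem, we can choose a rational point $\phi_x$ of $P_x$ for every $x\in\Xi$. For a marked point $(L,b,\eta)$, use \eqref{hyp} to pick $a\in P_b(L)$, and put
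\[\Phi(L,b,\eta)=\sum_{w\in\Lambda_L}\eta_w\big(\phi_{b(w)}-a(w)\big)\in\Q_p/\Z_p,\]
where $a(w)$ is the reduction of $a$. Since $\lambda_b$ vanishes on $A_b(L)$, this does not depend on $a$.

Let $\mathcal M$ be the free abelian group on marked points. Let $\mathcal F$ be the abelian group generated by symbols $[x,\chi]$, for $x\in\Xi$ and $\chi\in A_x(\kappa(x))^\vee$, with the only relations $[x,0]=0$. We extend $\Phi$ linearly to $\mathcal M$ and we define
\[\partial:\mathcal M\to\mathcal F,\qquad (L,b,\eta)\mapsto\sum_{w\in\Lambda_L}[b(w),\eta_w].\]

\begin{proposition}\label{recip}
The map $\Phi$ vanishes on the kernel of $\partial$.
\end{proposition}

For the proof, consider an element $\sum_i\epsilon_i(L_i,b_i,\eta_i)$ of the kernel, with $\epsilon_i=\pm1$. We put $\eta_{i,w}=0$ at the finite places $w\notin\Lambda_{L_i}$, and we call $(i,w)$ \emph{exceptional} if $\eta_{i,w}\neq0$. By assumption, the exceptional places can be grouped into pairs $\{(i,w),(i',w')\}$ with
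\[\epsilon_i=1,\qquad\epsilon_{i'}=-1,\qquad b_i(w)=b_{i'}(w'),\qquad\eta_{i,w}=\eta_{i',w'}.\]

\subsubsection{An auxiliary curve}

For each $i$, the local characters $\eta_{i,w}-\lambda_{L_{i,w}}\circ e\pi$ have sum zero on $H_{b_i}$. By Lemma \ref{PT}(ii), there is a class $\psi_i\in H^1(L_i,b_i^*W)$ such that
\begin{equation}\label{psi}
\langle q,\psi_i\rangle+\lambda_{L_{i,w}}(e\pi q)=\eta_{i,w}(q)
\end{equation}
for every finite place $w$ of $L_i$ and every $q\in A_{b_i}(L_{i,w})$. For a pair above a point $x\in\cU(\kappa(v))$, both local Galois modules are the unramified module $W_x$, and $\psi_{i,w}=\psi_{i',w'}$ in $H^1(k_v,W_x)$. For a large enough power $n$ of $p$, we may therefore assume that the $\psi_i$ have coefficients in $N=A^t[n]$ and that these equalities hold in $H^1(k_v,N_x)$.

\begin{lemma}\label{Y}
There exist a smooth affine curve $Y$ over $k$ without real points, a morphism $b:Y\to U$, a class $\psi\in H^1(Y,b^*N)$ and distinct closed points $y_i\in Y$ with residue fields $L_i$ such that:
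\begin{itemize}
\item[(i)] $b(y_i)=b_i$ and $\psi(y_i)=\psi_i$ for each $i$;
\item[(ii)] for each pair above a point $x\in\cU(\kappa(v))$, the points $y_{i,w}$ and $y_{i',w'}$ are joined by a disc whose image in $U$ belongs to $\cU(\cO_v\langle t\rangle)$ and has constant reduction $x$.
\end{itemize}
\end{lemma}

\begin{proof}
The Weil pairing embeds $N$ in the torus $G_0=R_{A[n]/\cU}\Gm$. Let $G=G_0/N$ and let $\psi\in H^1(G,N)$ be the class of the torsor $G_0\to G$. By Hilbert's Theorem 90, there are points $g_i\in G(L_i)$ above $b_i$ with $\psi(g_i)=\psi_i$.

Consider a pair above $x$. The completed local ring of $\cU$ at $x$ is $\cO_v[[s]]$. Over this ring, $N$, $G_0$ and $G$ come from group schemes $N_x$, $G_{0,x}$ and $G_x$ over $\cO_v$. The map
\[s\mapsto s(b_{i,w})+t\big(s(b_{i',w'})-s(b_{i,w})\big)\]
defines a point of $\cU(\cO_v\langle t\rangle)$ with constant reduction $x$. Since $\psi_{i,w}=\psi_{i',w'}$, we have $g_{i',w'}=g_{i,w}\,r$ in $G_x(k_v)$ for some $r\in G_{0,x}(k_v)$, which is the unit group of an \'etale algebra. By weak approximation, we can multiply the $g_{i'}$ with $\epsilon_{i'}=-1$ by global points of $G_0$ so that all these elements $r$ are close to $1$. Then $g_{i,w}(1+t(r-1))$ defines a disc in $G$ that joins $g_{i,w}$ to $g_{i',w'}$ and lies above the disc just constructed.

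Let $C$ be the affine quadric $x_1^2+x_2^2+x_3^2+x_4^2=-1$. Over each totally imaginary field $L_i$, it has a point and it satisfies weak approximation. So we can choose $c_i\in C(L_i)$ such that, for each pair, $c_{i,w}$ and $c_{i',w'}$ are close enough to be joined by a disc. We now apply Lemma \ref{curve} to the points $(g_i,c_i)$ of $Z=G_U\times_kC$. The condition on the discs in (ii) is open, and $Z$ has no real points.
\end{proof}

\subsubsection{A Brauer class}

Let $P_Y=P\times_UY$, so that $\Pic^0_{P_Y/Y}=b^*A^t$. The Leray spectral sequence gives an exact sequence
\[\Br_1(P_Y/Y)\to H^1(Y,\Pic_{P_Y/Y})\to H^3(Y,\Gm),\]
where $\Br_1(P_Y/Y)$ consists of the classes that vanish \'etale locally on $Y$. By Lemma \ref{H3}, the image of $\psi$ in the middle group lifts to a class $\beta\in\Br(P_Y)\{p\}$.

On a fibre with a rational point, identified with a fibre of $A$, the class $\beta$ agrees up to a constant and a universal sign with the cup-product of $\psi$ and the torsor $n:A\to A$ (\cite[Theorem 4.1.1]{Sko}). After possibly replacing $\beta$ by $-\beta$, we therefore have
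\begin{equation}\label{beta}
\inv_E\beta(a+q)-\inv_E\beta(a)=\langle q,\psi(y)\rangle
\end{equation}
for every finite extension $E$ of a non-archimedean completion of $k$, every $y\in Y(E)$, $a\in P_y(E)$ and $q\in A_y(E)$. For $a\in P_Y(E)$, put
\[h(a)=\inv_E\beta(a)+\lambda_E(\pi\theta(a)).\]
This function is locally constant, and all its values are killed by a fixed power $n'$ of $p$. If $L/k$ is finite and $a\in P_Y(L)$, then $L$ is totally imaginary. By global reciprocity and the vanishing of $\lambda$ on $A^0(k)$, we get
\begin{equation}\label{global}
\sum_{w\text{ finite}}h(a_w)=0.
\end{equation}

We say that $y\in Y(E)$ is \emph{neutral} if $P_y(E)$ is nonempty and $h$ is constant on it. We then denote this constant by $h(y)$. We will use three facts.
\begin{itemize}
\item[(N1)] Neutral points form an open subset of $Y(E)$, on which $h$ is locally constant. Indeed, $P_Y\to Y$ is smooth and proper.
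\item[(N2)] Every point $y\in Y(E)$ becomes neutral over some finite extension of $E$. By \eqref{beta}, it suffices to take an extension that splits $P_y$ and $\psi(y)$, and whose ramification index kills all the $\lambda_v$.
\item[(N3)] If $(i,w)$ is not exceptional, then $y_{i,w}$ is neutral. This follows from \eqref{psi} and \eqref{beta}.
\end{itemize}

For each pair above a point $x$, smoothness allows us to lift the disc of Lemma \ref{Y}(ii) to a disc in $P_Y$ whose image in $P$ has constant reduction $\phi_x$. Let $a_{i,w}$ and $a_{i',w'}$ be the endpoints of this lift. They have the same reduction in $P$, so Lemma \ref{disc}(i) gives $h(a_{i,w})=h(a_{i',w'})$. If $a\in P_{b_i}(L_i)$, then \eqref{psi} and \eqref{beta} give $h(a_{i,w})-h(a_w)=\eta_{i,w}(\phi_x-a(w))$. Applying \eqref{global} to $a$, we obtain
\[\Phi(L_i,b_i,\eta_i)=\sum_{w\text{ exceptional}}h(a_{i,w})+\sum_{w\text{ not exceptional}}h(y_{i,w}).\]
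When we sum with the signs $\epsilon_i$, the exceptional terms cancel. Proposition \ref{recip} is thus reduced to the equality
\begin{equation}\label{goal}
\sum_i\epsilon_i\sum_{w\text{ not exceptional}}h(y_{i,w})=0.
\end{equation}

\subsubsection{Proof of Proposition \ref{recip}}

\begin{proof}[Proof of \eqref{goal}]
The two points of a pair lie on the same connected component of $Y$, so we may treat each component separately. Assume then that $Y$ is geometrically connected over a number field $F$. A disc in $Y$ lies above a single place of $F$.

Let $Y^c$ be the smooth compactification of $Y$, of genus $g$, and let $D$ be its reduced boundary. We write $[z]$ for the class of a divisor $z$ of $Y$ in the Picard scheme $\mathbf P$ of line bundles on $Y^c$ trivialized along $D$. The neutral component $J$ of $\mathbf P$ is a semi-abelian variety. Put $d_0=2g+\deg D$. For $d\ge d_0$, the map $\Sym^dY\to\mathbf P^d$ is a bundle of affine spaces, and its fibres have no base point on $Y$. The fibre through $z$ consists of the divisors
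\begin{equation}\label{fibre}
z+\operatorname{div}(1+s),\qquad s\in H^0(Y^c,\cO(z-D)).
\end{equation}

Let $\nu$ be a finite place of $F$ and let $c\in\Q_p/\Z_p$. Denote by $\Omega_\nu^c$ the set of reduced effective divisors on $Y_{F_\nu}$ whose points are all neutral over their residue fields, with values of $h$ adding up to $c$. By (N1), it is open in $\coprod_d\Sym^dY(F_\nu)$. The closures satisfy $\overline\Omega{}_\nu^c+\overline\Omega{}_\nu^{c'}\subset\overline\Omega{}_\nu^{c+c'}$. Let $\Theta_\nu^c$ be the set of classes of the elements of $\Omega_\nu^c$ of degree at least $d_0$. It is open in $\mathbf P(F_\nu)$. We make three observations.

\medskip
(a) \emph{For every closed point $y$ of $Y_{F_\nu}$, all sufficiently divisible multiples of $y$ lie in $\overline\Omega{}_\nu^0$.} By (N2), $y$ is neutral over an extension $E$ of its residue field, say of degree $r$. It is a limit of neutral points of $Y(E)$ with residue field $E$. So $ry$ lies in some $\overline\Omega{}_\nu^c$ with $n'c=0$, and $n'ry\in\overline\Omega{}_\nu^0$.

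\medskip
(b) \emph{If $z\in\overline\Omega{}_\nu^c$ and $\omega\in\Theta_\nu^0$, then $[z]+\omega\in\Theta_\nu^c$.} Choose $z'\in\Omega_\nu^c$ so close to $z$ that $\omega+[z-z']\in\Theta_\nu^0$. The representatives of this class in $\Omega_\nu^0$ form a nonempty open subset of an affine space without base points. One of them is therefore disjoint from $z'$, and we add it to $z'$.

\medskip
(c) \emph{For every closed point $y$ of $Y$, all sufficiently divisible multiples of $[y]$ lie in $\Theta_\nu^0$.} By (a), some multiple $z$ of $y$ of degree at least $d_0$ lies in $\overline\Omega{}_\nu^0$. Choose $z'\in\Omega_\nu^0$ such that $[z-z']$ lies in a compact subgroup of $J(F_\nu)$. For $j$ sufficiently divisible, we have $[z']+j[z-z']\in\Theta_\nu^0$. Adding $(j-1)z'$ and using (b), we get $j[z]\in\Theta_\nu^0$.

\medskip
Now put $z^\pm=\sum_{\epsilon_i=\pm1}y_i$ and fix a closed point $y_0$ of $Y$. Choose a finite set $\Sigma$ of finite places of $F$. We take it so large that it contains the places below the exceptional ones and above those where $\lambda_v\neq0$, and that outside $\Sigma$ the following holds. The pair $(Y^c,D)$ has good reduction, $P_Y$ extends to a proper scheme over the resulting model of $Y$, the class $\beta$ extends to this scheme, and $y_0$, $z^+$ and $z^-$ do not meet $D$. Then $h$ vanishes above every point of $Y$ that is integral at a place outside $\Sigma$.

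For $\nu\in\Sigma$, write $z^\pm=g_\nu^\pm+e_\nu^\pm$ over $F_\nu$, where $e_\nu^\pm$ is the sum of the exceptional points. The points of $g_\nu^\pm$ are neutral by (N3). We extend $h$ additively and we put $c_\nu=h(g_\nu^+)-h(g_\nu^-)$. We must prove that $\sum_{\nu\in\Sigma}c_\nu=0$.

By (c), there is a multiple $z_0$ of $y_0$ such that $[z_0]\in\Theta_\nu^0$ for all $\nu\in\Sigma$. The divisor $e_\nu^+-e_\nu^-$ is a sum of differences of points joined by discs. By Lemma \ref{disc}(ii), there is an integer $m>0$ with $m\equiv1\bmod n'$ such that
\[[z_0]+m[e_\nu^+-e_\nu^-]\in\Theta_\nu^0\quad\text{for all }\nu\in\Sigma.\]
By (a), there is a multiple $m'>m$ of $n'$ such that $m'e_\nu^-\in\overline\Omega{}_\nu^0$ for all $\nu\in\Sigma$. Consider the effective divisor $z=mz^++(m'-m)z^-+z_0$ on $Y$. Over $F_\nu$, we have
\[z=\big(mg_\nu^++(m'-m)g_\nu^-+m'e_\nu^-\big)+\big(z_0+m(e_\nu^+-e_\nu^-)\big).\]
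The first term lies in $\overline\Omega{}_\nu^{c_\nu}$. By (b), we conclude that $[z]\in\Theta_\nu^{c_\nu}$ for all $\nu\in\Sigma$.

We apply strong approximation to the vector space in \eqref{fibre}, with no condition at the archimedean places. It gives a section $s$, integral outside $\Sigma$, such that $z'=z+\operatorname{div}(1+s)$ lies in $\Omega_\nu^{c_\nu}$ for all $\nu\in\Sigma$. Outside $\Sigma$, the divisor $z'$ does not meet $D$, so its points are integral. By \eqref{hyp}, the fibre of $P_Y$ at each closed point of $z'$ has a rational point. Summing \eqref{global} over these points, we get $\sum_{\nu\in\Sigma}c_\nu=0$.
\end{proof}

\subsection{Second step: a coherent choice of points over finite fields}

\begin{proposition}\label{coherent}
There exist elements $u_x\in A_x(\kappa(x))\{p\}$ for $x\in\Xi$, and $u_b\in H_b$ for all integral points $(L,b)$, such that:
\begin{itemize}
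\item[(i)] the image of $u_b$ at each place $w\in\Lambda_L$ is $u_{b(w)}$;
\item[(ii)] $u_b\bmod e=\zeta(b)$;
\item[(iii)] $\lambda(\cor_{L/k}(\pi u_b))=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\sigma:\mathcal F\to\bigoplus_{x\in\Xi}A_x(\kappa(x))^\vee$ be the map that sends $[x,\chi]$ to $\chi$. We first show that $\Phi$ vanishes on the kernel of $\sigma\partial$. If $\mathbf m$ is in this kernel, then $\partial\mathbf m$ is a linear combination of elements
\begin{equation}\label{rel}
[x,\chi'+\chi'']-[x,\chi']-[x,\chi''],
\end{equation}
where $x=b(w)$ for some integral point $(L,b)$ and some $w\in\Lambda_L$.

Apply Lemma \ref{PT}(i) three times, each time removing finitely many places from $\Lambda_L$. We obtain a marking $\eta$ of $(L,b)$ with $\eta_w=0$, and null families $\eta'$ and $\eta''$ with $\eta'_w=\chi'$ and $\eta''_w=\chi''$, whose three supports are pairwise disjoint away from $w$. The element
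\[(L,b,\eta+\eta'+\eta'')-(L,b,\eta+\eta')-(L,b,\eta+\eta'')+(L,b,\eta)\]
is killed by $\Phi$, and its image under $\partial$ is \eqref{rel}. Subtracting such elements from $\mathbf m$ and using Proposition \ref{recip}, we get $\Phi(\mathbf m)=0$.

So $\Phi$ defines a character of the image of $\sigma\partial$. We extend it to $\bigoplus_xA_x(\kappa(x))^\vee$, which gives an element $(q_x)$ of $\prod_xA_x(\kappa(x))\{p\}$. After replacing each $\phi_x$ by $\phi_x-q_x$, we have $\Phi=0$.

Let $(L,b)$ be an integral point and let $a\in P_b(L)$. Markings exist by Lemma \ref{PT}(i), so every null family is a difference of two markings. The image of $(\phi_{b(w)}-a(w))_w$ in $\prod_{w\in\Lambda_L}A_{b(w)}(\kappa(w))\{p\}$ is therefore killed by all the null families. By Pontryagin duality, it comes from an element $c_b$ of the compact group $H_b$. For any marking $\eta$, we have $\lambda_b(c_b)=\Phi(L,b,\eta)=0$.

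Let $u_x$ be the $p$-primary component of $\theta(\phi_x)$, and put $u_b=\delta(\theta(a))+ec_b$. Then (i) holds by construction, and (ii) follows from \eqref{zeta}. Finally, (iii) holds because $\lambda$ vanishes on $A^0(k)$ and $\lambda_b(c_b)=0$.
\end{proof}

\subsection{Third step: gluing}

Let $n>1$ be a power of $p$ divisible by $e$, and put $M=A[n]$. We denote by $\bar u_x\in H^1(x,M)$ and $\bar u_b\in H^1(\cO_{L,S},b^*M)$ the reductions of the classes of Proposition \ref{coherent}.

\begin{lemma}\label{split}
There is a connected finite \'etale Galois cover $\cU''\to\cU$ that splits $M$ and $\zeta$, and such that $\bar u_x=0$ for every $x\in\cU(\kappa(v))$ that lifts to $\cU''(\kappa(v))$.
\end{lemma}

\begin{proof}
By the choice of $S$, there is a connected finite \'etale cover $\cU'\to\cU$ that splits $M$ and $\zeta$, whose ring of constants $R'=\cO_{k',S}$ contains $\sqrt{-1}$, and which has a point $o\in\cU'(R')$. By Abhyankar's lemma (\cite[XIII.5]{SGA1}), $\cU'$ is the complement of a nonempty finite \'etale divisor $\cD$ in a smooth projective $R'$-curve $\mathcal C$ with geometrically connected fibres. Let $\mathcal J$ be the generalized Jacobian of $(\mathcal C,\cD)$. Let $k''$ be the maximal abelian extension of $k'$ of exponent $n$ that is unramified outside $S$. It is a finite extension. We choose $\cU''$ so that it dominates $\cU'\otimes_{R'}\cO_{k'',S}$ and splits the pull-back of $n:\mathcal J\to\mathcal J$ by the map $x'\mapsto[x'-o]$.

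Suppose that $x$ lifts to $\cU''(\kappa(v))$. Then it lifts to a rational point $x'$ of the fibre of $\cU'$ at a place $v'$ of $k'$ of degree one. This place splits completely in $k''$, and $[x'-o]=nj$ for some $j\in\mathcal J(\kappa(v'))$. For $r$ large, the class $r[o]-j$ contains an effective divisor $\Delta$ of $\cU'_{v'}$ that avoids $x'$. Then
\[[x'+n\Delta]=(nr+1)[o].\]
Put $\cL=\cO_{\mathcal C}((nr+1)o)$. The divisor $x'+n\Delta$ is cut out on $\mathcal C_{v'}$ by a section of $\cL$ that agrees along $\cD$ with the canonical section $1$. For $r$ large, it lifts to a section $s\in1+H^0(\mathcal C,\cL(-\cD))$.

Since $n\ge2$, the map $H^0(\mathcal C,\cL(-\cD))\to\bigoplus_{y\in\Delta}\cL\otimes\kappa(y)$ is surjective for $r$ large. Let $\varpi\in R'$ be a uniformizer at $v'$. After adding to $s$ a suitable element of $\varpi H^0(\mathcal C,\cL(-\cD))$, we may assume that $s\notin\mathfrak m_y^2\cL$ for every point $y$ of $\Delta$.

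The zero scheme $\mathcal Z$ of $s$ does not meet $\cD$. It is thus contained in $\cU'$, and it is finite and flat over $R'$. It is regular above $v'$, where its fibre is $x'+n\Delta$. Hence its generic fibre is the spectrum of a product of fields $L_i\supset k'$, which give integral points $(L_i,b_i)$. Among the places of the $L_i$ above $v'$, one place $w_0$ has degree one and reduces to $x'$. All the others have ramification index divisible by $n$.

Since $M$ is constant on $\cU'$, each $\bar u_{b_i}$ is a homomorphism $G_{L_i}\to M$ that is unramified outside $S$. By class field theory, $\sum_i\cor_{L_i/k'}\bar u_{b_i}$ is unramified outside $S$, so it factors through $\mathrm{Gal}(k''/k')$. Its value at the Frobenius of $v'$ is therefore
\[0=\sum_i\sum_{w\mid v'}e(w/v')\,\bar u_{b_i}(\Fr_w).\]
Only the term at $w_0$ survives. By Proposition \ref{coherent}(i), it is $\bar u_x$.
\end{proof}

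\begin{proposition}\label{glue}
There is a class $\bar u\in H^1(\cU,M)$ that lifts $\zeta$ and satisfies $\bar u(x)=\bar u_x$ for all $x\in\Xi$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the Galois group of $\cU''\to\cU$. Call a finite subset of $\Xi$ \emph{complete} if its points lie above distinct places and their Frobenius classes exhaust the conjugacy classes of $\Gamma$. By Chebotarev's theorem for arithmetic schemes (\cite[Theorem 7]{Zeta}), there are complete sets avoiding any given finite set of places. A cocycle $c$ of $\Gamma$ is trivial at a point with Frobenius $\gamma$ if and only if $c(\gamma)\in(\gamma-1)M$. So two classes of $H^1(\Gamma,M)$ that agree on a complete set agree on all of $\Xi$.

We claim that, for each complete set $\Xi_0$, some class $\bar u\in H^1(\Gamma,M)$ lifts $\zeta$ and satisfies $\bar u(x)=\bar u_x$ on $\Xi_0$. Take an integral point $(L,b)$ through $\Xi_0$, as in Lemma \ref{points}. The image of $G_L$ in $\Gamma$ meets every conjugacy class, so it equals $\Gamma$. Let $L''/L$ be the corresponding extension. By Lemma \ref{split} and Proposition \ref{coherent}(i), the restriction of $\bar u_b$ to $L''$ is a homomorphism that is trivial at all the places of $\Lambda_{L''}$. It is therefore zero, and $\bar u_b$ is inflated from a class $\bar u\in H^1(\Gamma,M)$. The classes $\bar u\bmod e$ and $\zeta$ of $H^1(\Gamma,A[e])$ have the same inflation to $G_L$ by Proposition \ref{coherent}(ii), so they are equal. This proves the claim.

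Fix such $\Xi_0$ and $\bar u$, and let $x\in\Xi$. Choose a complete set $\Xi_1$ that avoids the places below $\Xi_0\cup\{x\}$. The claim for $\Xi_0\cup\Xi_1$ shows that $\bar u(x_1)=\bar u_{x_1}$ for all $x_1\in\Xi_1$. The claim for $\Xi_1\cup\{x\}$ then shows that $\bar u(x)=\bar u_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
The groups $H^1(\cU,A[n])$ are finite. As $n$ grows, the classes allowed by Proposition \ref{glue} thus form an inverse system of nonempty finite sets. In the limit, we get a lift $u\in H^1(\cU,T)$ of $\zeta$ such that $u(x)=u_x$ for all $x\in\Xi$. By Lemma \ref{PT}(i), we have $u(b_0)=u_{b_0}$. Proposition \ref{coherent}(iii) then gives
\[\lambda\big(\cor_{L_0/k}(\pi u(b_0))\big)=0.\]

We now let $\lambda$ vary. The lifts of $\zeta$ form a coset of a compact subgroup of $H^1(\cU,T)$. Their images under $u\mapsto\cor_{L_0/k}(\pi u(b_0))$ form a coset $q+Q'$ of a closed subgroup $Q'$ of $Q$. We have shown that every character of $Q$ vanishes at some point of this coset. In particular, every character of $Q/Q'$ vanishes at $q$. Hence the coset contains $0$, as required.
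\end{proof}

\end{document}
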